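\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\X{\mathbb{X}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\dist{\mathrm{dist}}
\def\endpf{\hfill$\Box$\medskip}

\begin{document}

\title{\bf A Peano Theorem for Backward Stochastic Evolution Equations, with Applications to Quadratic Systems and Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a backward stochastic evolution equation with a general filtration and a compact semigroup has a transposition solution whenever its generator is continuous and of linear growth. In particular, Peano's existence theorem holds for systems of backward stochastic differential equations, on the given probability space and without any Markov or monotonicity assumption. The same method solves non-Markovian systems of quadratic growth, for bounded terminal data of any size, under an a priori boundedness condition alone. Both results follow from a compactness theorem for backward approximation schemes. As an application, we obtain Nash equilibria for stochastic differential games with random coefficients.
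\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. 60H10, 60H15, 91A15, 93E20

\medskip

\noindent{\bf Key Words}. Backward stochastic evolution equations, transposition solution, continuous generator, quadratic growth, Nash equilibrium.

\section{Introduction}

Fix $T>0$ and $d\in\N$. Let $(\Omega,\cF,\F,\P)$, with $\F=\{\cF_t\}_{t\in[0,T]}$, satisfy the usual conditions, and let $w$ be a $d$-dimensional $\F$-Brownian motion. The filtration may be larger than the one generated by $w$. Let $H$ be a real separable Hilbert space, and let $A$ generate a $C_0$-semigroup $\{S(t)\}_{t\ge0}$ on $H$. We write $L^2_{\cF_t}(\Omega;H)$ for the square integrable $\cF_t$-measurable variables and $L^2_\F(s,t;H)$ for the square integrable progressive processes. The space $L^2_\F(\Omega;D([s,t];H))$ consists of the adapted c\`adl\`ag processes with square integrable supremum. The letter $C$ denotes a constant which may change from line to line.

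Our first object is the backward stochastic evolution equation (BSEE)
\begin{equation}\label{bsee}
\left\{\begin{array}{ll}
dy=-A^*y\,dt+f(t,y,Y)\,dt+Y\,dw(t)&\mbox{in }[0,T),\\
y(T)=y_T.
\end{array}\right.
\end{equation}
The generator $f:[0,T]\times\Omega\times H\times H^d\to H$ is always assumed to be progressive in $(t,\omega)$ and continuous in $(y,z)$. For \eqref{bsee} we add only the growth condition
\begin{equation}\label{lin}
|f(t,y,z)|\le g(t)+L(|y|+|z|),\qquad g\in L^2_\F(0,T;\R),\quad L>0 .
\end{equation}

For Lipschitz generators and the Brownian filtration, \eqref{bsee} was solved in \cite{PP} and \cite{HP}. L\"u and Zhang \cite{LZ0,LZ} treated general filtrations by their transposition method. In the deterministic theory the Lipschitz condition serves only for uniqueness. Continuity gives existence, by Peano's theorem in finite dimensions and by Pazy's theorem \cite{Pazy} for compact semigroups.

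As far as we know, the corresponding question for \eqref{bsee} has remained open even when $H=\R^2$, $A=0$, $f$ is bounded and $\F$ is Brownian. The known answers need further structure. Scalar equations are solved by comparison \cite{LS}, and Markovian systems by using densities of the forward diffusion \cite{HLP}. In \cite{Ham}, $f$ is uniformly continuous and each of its components depends only on its own row of $z$. Weak solutions, on another probability space, have been constructed when $f$ is independent of $z$ \cite{BER} or affine in $z$ \cite{BR}.

Our second object is the $\R^m$-valued backward stochastic differential equation (BSDE)
\begin{equation}\label{bsde}
y(t)=y_T-\int_t^Tf(s,y(s),Y(s))\,ds-\int_t^TY(s)\,dw(s)-N(T)+N(t),
\end{equation}
where $f$ may grow quadratically in $z\in\R^{m\times d}$. Here $N$ is a square integrable martingale orthogonal to $w$, with $N(0)=0$. It vanishes when $\F$ is generated by $w$. The scalar case is due to Kobylanski \cite{Ko}, and the case of systems is one of Peng's open problems \cite{Peng}. Some hypothesis is necessary, because such a system may have no solution \cite{FR}. We use the following one.

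\medskip

\noindent{\bf (Q)} {\it There are $L>0$, a progressive process $g\ge0$ with $\int_0^Tg\,dt\in L^\infty(\Omega)$, and $a_1,\dots,a_M\in\R^m$ with $\max_i\langle a_i,v\rangle\ge|v|$ for all $v\in\R^m$, such that}
\begin{equation}\label{Q}
\langle a_i,f(t,y,z)\rangle\ge-g(t)-L|z^\top a_i|(1+|z|),\qquad i=1,\dots,M .
\end{equation}

This is essentially the weak a priori boundedness condition of Xing and \v Zitkovi\'c \cite{XZ}. They proved existence for Markovian data under this condition together with the structure condition of Bensoussan and Frehse \cite{BF}. Non-Markovian results have required, for instance, small data \cite{Te}, or a diagonal \cite{HT} or triangular \cite{JZ} structure.

We show that \eqref{bsee} is solvable under \eqref{lin} whenever $S(t)$ is compact for $t>0$ (Theorem \ref{th-peano}). This includes every system in finite dimensions. We also show that \eqref{bsde} is solvable under (Q) for every bounded $y_T$, provided that all $\F$-martingales are continuous (Theorem \ref{th-quad}). Uniqueness is not claimed. It already fails for ordinary differential equations.

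Let us explain the difficulty. In Peano's proof, one solves regularized equations and extracts a convergent subsequence. For \eqref{bsee}, regularized solutions $(y^n,Y^n)$ are bounded in $L^2$, but they may oscillate in $\omega$, and weak limits do not pass through $f$. At a single time $t$ the oscillation can be removed: one lets the index $n$ be an $\cF_t$-measurable random variable, and then solves the equation again before $t$. Working backward, one can treat any finite set of times. However, inserting a new time changes the solution at all earlier times, so this procedure gives no limit.

We therefore consider all limits of approximate solutions at once, together with a record of their oscillation. Among the collections of such limits which can be pasted and continued backward, we select a minimal one. Minimality forces the elements without oscillation at any given time to be dense. Baire's theorem then removes the oscillation at countably many times simultaneously.

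Several ingredients are borrowed. Random subsequences are standard in arbitrage theory \cite{KS}. The closest existence argument known to us is that of Mertens and Parthasarathy \cite{MP} for games in discrete time. The selection of a subfamily stable under pasting is in the spirit of Krylov \cite{Kr}, and the category method goes back to the theory of differential inclusions \cite{Ce}. The iterated exponentials in Section \ref{s4} are adapted from \cite{BF}.

Section \ref{s2} contains the compactness theorem. Sections \ref{s3} and \ref{s4} apply it to \eqref{bsee} and \eqref{bsde}, and Section \ref{s5} treats games.

\section{A compactness theorem for backward schemes}\label{s2}

Let $D\subset[0,T]$ be a countable set containing $0$ and $T$, and put $D_t=D\cap[t,T]$. Let $K$ be a compact metric space. An {\it adapted family on $D_t$} is a family $y=(y_r)_{r\in D_t}$ in which $y_r$ is a $K$-valued $\cF_r$-measurable variable. Variables which agree almost surely are identified. If $y$ is defined on $D_s$ and $s\le t$, we write $y|_t$ for its restriction to $D_t$, and we call $y$ an {\it extension} of $y|_t$.

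\begin{definition}\label{def-scheme}
A backward scheme consists of nonempty sets $\cA^n_t$ $(n\in\N$, $t\in D)$ of adapted families on $D_t$ such that:

{\rm(A1)} $\cA^{n+1}_t\subset\cA^n_t$;

{\rm(A2)} if $y,y'\in\cA^n_t$ and $B\in\cF_t$, then the family equal to $y$ on $B$ and to $y'$ outside $B$ belongs to $\cA^n_t$;

{\rm(A3)} if $s<t$, then every element of $\cA^n_t$ has an extension in $\cA^n_s$.
\end{definition}

In our applications, $\cA_t^n$ consists of approximate solutions on $[t,T]$, and the accuracy increases with $n$.

\begin{theorem}\label{th-comp}
For every backward scheme there exist $y^n\in\cA^n_0$, $n\in\N$, such that $\{y^n_r\}_{n=1}^\infty$ converges in probability for every $r\in D$.
\end{theorem}

\begin{remark}
No continuity is required of the extensions in {\rm(A3)}. On the other hand, {\rm(A2)} cannot be omitted. Indeed, take $D=\{0,T\}$, independent symmetric signs $\epsilon_k$, $\cA^n_T=\{\epsilon_k:k\ge n\}$ and $\cA^n_0=\{(1,\epsilon_k):k\ge n\}$.
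\end{remark}

{\it Proof of Theorem \ref{th-comp}}\,: There are five steps.

\medskip

{\bf Step 1.} We reduce to countably generated $\sigma$-fields. There exist countable algebras $\cG_t\subset\cF_t$, increasing in $t\in D$, and nonempty countable sets $\cB^n_t\subset\cA^n_t$ with two properties. First, $y_r$ has a $\sigma(\cG_r)$-measurable version for every $y\in\cB^n_t$ and $r\in D_t$. Second, the sets $\cB^n_t$ satisfy (A1), (A3), and (A2) for $B\in\cG_t$.

To obtain them, start with trivial algebras and one element of each $\cA^n_t$. Each requirement asks that countably many sets or families be added to those already chosen. Add all of them, repeat this countably many times, and take the union.

We may thus assume that $\cF_t=\sigma(\cG_t)$, with (A2) known only for $B\in\cG_t$. Completeness and right continuity of the filtration are not used in this proof.

\medskip

{\bf Step 2.} We introduce a space of generalized limits. Embed $K$ as a closed subset of the cube $\{p\in\ell^2:0\le p_j\le2^{-j}\}$, and put
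$$
\cC=\big\{(p,q)\in\ell^2\times\R:\ 0\le p_j\le2^{-j}\ (j\in\N),\ \ |p|^2\le q\le1\big\}.
$$
This set is compact and convex, and it contains $0$. Let $\X_t$ be the set of $\cC$-valued adapted families $x=(x_r)_{r\in D_t}$, and write $x_r=(p_r,q_r)$. We call $x$ {\it pure at $r$} if $q_r=|p_r|^2$ almost surely. We regard $\cA^n_t$ as a subset of $\X_t$ by identifying $y_r$ with $(y_r,|y_r|^2)$.

For $x\in\X_t$, set
$$
\Lambda_tx=\Big(\E[\chi_Gx_r\mid\cF_t]\Big)_{r\in D_t,\;G\in\cG_T}.
$$
This is an $\cF_t$-measurable variable with values in a countable product of copies of $\cC$. Fix a metric $\dist\le1$ on this compact product, and define
$$
\rho_t(x,x')=\E\,\dist(\Lambda_tx,\Lambda_tx').
$$
Since $\cG_T$ generates $\cF_T$, this is a metric on $\X_t$. It is separable because $\cF_t$ is countably generated. We need three facts.

\smallskip

(a) {\it If $\Lambda_tx^k$ converges almost surely, then there is $x\in\X_t$ such that $\Lambda_tx^k\to\Lambda_tx$ almost surely, and $x^k_r\to x_r$ weakly in $L^2(\Omega;\ell^2\times\R)$ for each $r\in D_t$.}

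Indeed, $\E(\chi_Gx^k_r)$ converges for every $G\in\cG_T$. Hence the bounded sequence $x^k_r$ has a weak limit $x_r$. The $\cC$-valued $\cF_r$-measurable variables form a closed convex subset of $L^2$, so $x\in\X_t$. Conditional expectations are weakly continuous, so the almost sure limit of $\Lambda_tx^k$ is $\Lambda_tx$.

\smallskip

(b) {\it The space $(\X_t,\rho_t)$ is complete. If $x^k\to x$ in $\X_t$, then $x^k_r\to x_r$ weakly in $L^2$ for every $r\in D_t$, and $x^k_t\to x_t$ in probability.}

The first two assertions follow from (a) by passing to subsequences. The last holds because $x_t$ is one of the coordinates of $\Lambda_tx$.

\smallskip

Call $\cE\subset\X_t$ {\it stable} if $\sum_i\chi_{B_i}x^i\in\cE$ whenever $x^i\in\cE$ and $\{B_i\}\subset\cF_t$ is a countable partition of $\Omega$.

\smallskip

(c) {\it The closure of $\cA_t^n$ is stable, and so is the closure of any stable set.}

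Indeed, for such a partition,
\begin{equation}\label{local}
\Lambda_t\Big(\sum_i\chi_{B_i}x^i\Big)=\sum_i\chi_{B_i}\Lambda_tx^i .
\end{equation}
Hence $\sum_i\chi_{B_i}x^i$ changes little in $\rho_t$ if we approximate the $x^i$, or alter the partition on a set of small probability. Up to such a set, any countable partition in $\cF_t$ agrees with a finite partition in $\cG_t$.

\medskip

{\bf Step 3.} We prove the following assertion.

\smallskip

$(*)$ {\it Let $s\le t$ belong to $D$, let $\cE^1\supset\cE^2\supset\cdots$ be closed stable subsets of $\X_s$, and let $x^n\in\cE^n$. Then $\bigcap_n\cE^n\neq\emptyset$. If, in addition, $x^n|_t\to x$ in $\X_t$, then $\bigcap_n\cE^n$ contains an extension of $x$.}

\smallskip

For the second statement, we first pass to a subsequence so that $\Lambda_t(x^n|_t)\to\Lambda_tx$ almost surely. After relabelling we still have $x^n\in\cE^n$.

The cluster points of $\{\Lambda_sx^n\}$ form a nonempty compact random set. Its distance from a fixed point $v$ is the $\cF_s$-measurable variable $\liminf_n\dist(v,\Lambda_sx^n)$. By the Kuratowski--Ryll-Nardzewski theorem, this set has an $\cF_s$-measurable selection $\Lambda$. Let $\nu_k$ be the least $n\ge k$ with $\dist(\Lambda_sx^n,\Lambda)<1/k$, and put
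$$
\tilde x^k=\sum_{n\ge k}\chi_{\{\nu_k=n\}}x^n .
$$
By stability, $\tilde x^k\in\cE^k$. By \eqref{local}, $\Lambda_s\tilde x^k\to\Lambda$ almost surely. Thus (a) gives a limit $\tilde x$ of $\tilde x^k$ in $\X_s$, and $\tilde x\in\bigcap_n\cE^n$.

The sets $\{\nu_k=n\}$ also belong to $\cF_t$, and $\nu_k\ge k$. Therefore, under the additional hypothesis, \eqref{local} gives $\Lambda_t(\tilde x^k|_t)\to\Lambda_tx$ almost surely. For $r\in D_t$, both $x_r$ and $\tilde x_r$ are then the weak limit of $\tilde x^k_r$. Hence $\tilde x|_t=x$, and $(*)$ is proved.

\medskip

{\bf Step 4.} Put $\cX^0_t=\bigcap_n\overline{\cA^n_t}$. By (b),
\begin{equation}\label{pure}
\mbox{every element of $\cX^0_t$ is pure at $t$.}
\end{equation}
By a {\it system} we mean a family $\cX=(\cX_t)_{t\in D}$ of nonempty closed stable sets $\cX_t\subset\cX^0_t$ such that, for $s<t$, each element of $\cX_t$ has an extension in $\cX_s$. We order systems by inclusion for all $t$, and we show that a minimal system exists.

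First, $\cX^0$ is a system. Its sets are closed and stable by (c), and nonempty by $(*)$. Given $x\in\cX^0_t$, choose elements of $\cA^n_t$ converging to $x$, and extend them to $x^n\in\cA^n_s$ by (A3). Then $(*)$, with $\cE^n=\overline{\cA^n_s}$, gives an extension of $x$ in $\cX^0_s$.

Next, consider a chain of systems. Each $\X_t$ is separable and $D$ is countable. By the Lindel\"of property, the chain contains a decreasing sequence $\cX^1,\cX^2,\dots$ which has the same intersection as the whole chain, for every $t$. These intersections are closed and stable, and they are nonempty by $(*)$. If $x\in\bigcap_n\cX^n_t$, choose extensions $x^n\in\cX^n_s$ of $x$. Then $(*)$ gives an extension in $\bigcap_n\cX^n_s$. So the intersection of the chain is a system.

By Zorn's lemma there is a minimal system, which we denote by $\cX$.

\medskip

{\bf Step 5.} Fix $r\in D$. We claim that the elements which are pure at $r$ are dense in $\cX_0$. For $r=0$ this follows from \eqref{pure}. For $r>0$, define
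$$
\cX'_t=\cX_t\quad(t\ge r),\qquad
\cX'_t=\overline{\{x\in\cX_t:\ x\mbox{ is pure at }r\}}\quad(t<r).
$$
These sets are closed, stable and contained in $\cX_t$. Let $s<t$ and $x\in\cX'_t$. We show that $x$ has an extension in $\cX'_s$.

If $r\le s$, this holds because $\cX$ is a system. If $s<r\le t$, first extend $x$ to an element of $\cX_r$, which is pure at $r$ by \eqref{pure}. Any further extension in $\cX_s$ belongs to $\cX'_s$. If $t<r$, then $x$ is a limit of elements of $\cX_t$ which are pure at $r$. Their extensions $x^n\in\cX_s$ are pure at $r$ as well. Now apply $(*)$ with $\cE^n=\cX'_s$ for all $n$.

Since $\cX'_T=\cX_T\ne\emptyset$, all the sets $\cX'_t$ are nonempty, and $\cX'$ is a system. Minimality gives $\cX'_0=\cX_0$, which proves the claim.

By (b), the nonnegative function $\delta_r(x)=\E q_r-\E|p_r|^2$ is upper semicontinuous on $\cX_0$. By the claim, it vanishes on a dense set. Hence each set $\{\delta_r<1/k\}$ is open and dense in the nonempty complete metric space $\cX_0$. Baire's theorem gives an $x\in\cX_0$ which is pure at every $r\in D$.

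Finally, $x\in\cX^0_0$, so there are $y^n\in\cA^n_0$ converging to $x$ in $\X_0$. For each $r\in D$, we have $y^n_r\to p_r$ weakly in $L^2$, and
$$
\E|y^n_r|^2\to\E q_r=\E|p_r|^2 .
$$
Thus $y^n_r\to p_r$ strongly in $L^2$, and the theorem follows.\endpf

From now on, $D=\{j2^{-k}T:\ k\in\N,\ 0\le j\le2^k\}$.

\section{Solvability of BSEEs with continuous generators}\label{s3}

We recall the notion of solution from \cite{LZ}. Let $0\le t_0<t_1\le T$, $\eta\in L^2_{\cF_{t_1}}(\Omega;H)$ and $\varphi\in L^2_\F(t_0,t_1;H)$, and consider
\begin{equation}\label{linear}
dy=-A^*y\,dt+\varphi\,dt+Y\,dw(t)\quad\mbox{in }[t_0,t_1),\qquad y(t_1)=\eta .
\end{equation}

\begin{definition}\label{def-tr}
A pair $(y,Y)\in L^2_\F(\Omega;D([t_0,t_1];H))\times L^2_\F(t_0,t_1;H^d)$ is a transposition solution of \eqref{linear} if
\begin{equation}\label{dual}
\E\langle x(t_1),\eta\rangle-\E\int_t^{t_1}\langle x,\varphi\rangle ds
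=\E\langle\xi,y(t)\rangle+\E\int_t^{t_1}\big(\langle\psi_1,y\rangle+\langle\psi_2,Y\rangle\big)ds
\end{equation}
for all $t\in[t_0,t_1]$, $\xi\in L^2_{\cF_t}(\Omega;H)$, $\psi_2\in L^2_\F(t,t_1;H^d)$ and progressive $H$-valued $\psi_1$ with $\E(\int_t^{t_1}|\psi_1|ds)^2<\infty$. Here $x$ is the mild solution of
$$
dx=(Ax+\psi_1)ds+\psi_2\,dw(s),\qquad x(t)=\xi .
$$
A transposition solution of \eqref{bsee} is a pair which solves \eqref{linear} on $[0,T]$ with $\eta=y_T$ and $\varphi=f(\cdot,y,Y)$.
\end{definition}

\begin{theorem}\label{th-peano}
Assume that $S(t)$ is compact for every $t>0$, and that $f$ is continuous in $(y,z)$ and satisfies \eqref{lin}. Then \eqref{bsee} has a transposition solution for every $y_T\in L^2_{\cF_T}(\Omega;H)$.
\end{theorem}

\begin{remark}
The theorem covers systems of backward stochastic heat equations on a bounded domain, with continuous pointwise nonlinearities of linear growth. Some compactness is needed even in the deterministic theory, since Peano's theorem fails for $A=0$ in every infinite dimensional space {\rm\cite{Go}}.
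\end{remark}

We use the following known result.

\begin{lemma}[{\cite[Theorem 2.1, with $p=2$]{LZ}}]\label{lm-lip}
Let $f$ be uniformly Lipschitz in $(y,z)$, with $f(\cdot,0,0)\in L^2_\F(0,T;H)$. Then, on any interval $[t_0,t_1]$ and for any terminal value in $L^2_{\cF_{t_1}}(\Omega;H)$, the equation in \eqref{bsee} has a unique transposition solution.
\end{lemma}

In particular, \eqref{linear} is uniquely solvable. We record some direct consequences of \eqref{dual}. Taking $\psi_1=\psi_2=0$ gives
\begin{equation}\label{mild}
y(t)=\E\Big[S^*(t_1-t)\eta-\int_t^{t_1}S^*(s-t)\varphi(s)ds\,\Big|\,\cF_t\Big].
\end{equation}
Taking $\xi=0$ and $\psi_1=0$ gives a bound for $Y$. Together they yield
\begin{equation}\label{est}
\sup_{t\in[t_0,t_1]}\E|y(t)|^2+\E\int_{t_0}^{t_1}|Y|^2ds
\le C\Big(\E|\eta|^2+(t_1-t_0)\,\E\int_{t_0}^{t_1}|\varphi|^2ds\Big),
\end{equation}
where $C$ depends only on $\sup_{t\le T}\|S(t)\|$.

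Subtracting or adding two identities of the form \eqref{dual} shows that solutions can be restricted to subintervals and concatenated along adjacent intervals. Multiplying the test data by $\chi_B$, for $B\in\cF_{t_0}$, shows that $(\chi_By,\chi_BY)$ solves \eqref{linear} with data $(\chi_B\eta,\chi_B\varphi)$. We call the last property {\it locality}.

\medskip

{\it Proof of Theorem \ref{th-peano}}\,: There are three steps.

\medskip

{\bf Step 1.} We construct a backward scheme. Let $\Pi_k$ be orthogonal projections of finite rank on $H\times H^d$ which increase to the identity. Let $\theta_k$ be a smooth probability density on the range of $\Pi_k$, supported in the ball of radius $1/k$. Put $\hat f_k=kf/\max\{k,|f|\}$ and
$$
f_k(t,v)=\int\hat f_k(t,\Pi_kv+v')\,\theta_k(v')\,dv',\qquad v=(y,z).
$$
Each $f_k$ is bounded and uniformly Lipschitz in $v$. Moreover,
\begin{equation}\label{growth}
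|f_k(t,y,z)|\le g(t)+C(1+|y|+|z|),
\end{equation}
with $C$ independent of $k$, and the continuity of $f$ gives
\begin{equation}\label{cc}
f_{k_n}(t,v_n)\to f(t,v)\qquad\mbox{whenever }k_n\to\infty\mbox{ and }v_n\to v .
\end{equation}

For $t\in D$ with $t<T$, let $\cS^n_t$ be the set of triples $(y,Y,\varphi)$ such that $\varphi\in L^2_\F(t,T;H)$, the pair $(y,Y)$ solves \eqref{linear} on $[t,T]$ with $\eta=y_T$, and
\begin{equation}\label{incl}
\varphi(s,\omega)\in\big\{f_k\big(s,\omega,y(s,\omega),Y(s,\omega)\big):\ k\ge n\big\}\qquad\mbox{for a.e. }(s,\omega).
\end{equation}
The set $\cS^n_T$ consists of the single value $y(T)=y_T$.

These sets decrease in $n$. By locality, two elements of $\cS^n_t$ can be pasted along any $B\in\cF_t$. An element of $\cS^n_t$ can be extended to $\cS^n_s$ for $s<t$: apply Lemma \ref{lm-lip} on $[s,t]$, with generator $f_n$ and terminal value $y(t)$, and concatenate. In particular, all the sets are nonempty.

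Let $\{e_j\}$ be an orthonormal basis of $H$, and put $Jv=(\tanh\langle v,e_j\rangle)_j$. This map takes values in a compact product of intervals. The sets
$$
\cA^n_t=\big\{(Jy(r))_{r\in D_t}:\ (y,Y,\varphi)\in\cS^n_t\big\}
$$
form a backward scheme. By Theorem \ref{th-comp}, there are $(y^n,Y^n,\varphi^n)\in\cS^n_0$ such that $\langle y^n(r),e_j\rangle$ converges in probability in $[-\infty,\infty]$, for all $r\in D$ and all $j$.

\medskip

{\bf Step 2.} We show that $y^n(r)$ converges in $L^2(\Omega;H)$ for each $r\in D$. For $B\in\cF_r$, we have
\begin{equation}\label{apriori}
\E\,\chi_B\Big(|y^n(r)|^2+\int_r^T|\varphi^n|^2ds\Big)
\le C\,\E\,\chi_B\Big(1+|y_T|^2+\int_0^Tg^2ds\Big),
\end{equation}
with $C$ independent of $n$, $r$ and $B$. To see this, apply \eqref{est} to $(\chi_By^n,\chi_BY^n)$ on a subinterval of $[r,T]$, and bound $\varphi^n$ by \eqref{growth}. If the subinterval is shorter than a fixed constant, the terms containing $y^n$ and $Y^n$ can be absorbed on the left. Iterating backward from $T$ gives \eqref{apriori}.

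By \eqref{apriori}, $|y^n(r)|^2$ is dominated by an integrable variable, and $\varphi^n$ is bounded in $L^2$. Hence every coordinate of $y^n(r)$ converges in $L^2(\Omega)$. This suffices if $\dim H<\infty$. Otherwise, let $\pi_l$ be the projection onto the span of $e_1,\dots,e_l$. By \eqref{mild},
$$
\E\big|(I-\pi_l)\big(y^n(r)-y^k(r)\big)\big|^2
\le C\int_0^T\|(I-\pi_l)S^*(s)\|^2ds .
$$
Since $S^*(s)$ is compact for $s>0$, the right side tends to $0$ as $l\to\infty$. Thus $y^n(r)$ is a Cauchy sequence in $L^2(\Omega;H)$.

\medskip

{\bf Step 3.} Let $\delta=2^{-l}T$. Apply \eqref{est} to the difference of two solutions on each interval $[(j-1)\delta,j\delta]$, and sum over $j$. We obtain
$$
\E\int_0^T\big(|y^n-y^k|^2+|Y^n-Y^k|^2\big)ds
\le C\sum_{j=1}^{2^l}\E|y^n(j\delta)-y^k(j\delta)|^2+C\delta .
$$
Let $n,k\to\infty$, and then $l\to\infty$. It follows that $(y^n,Y^n)$ converges in $L^2_\F(0,T;H\times H^d)$ to some $(y,Y)$. Along a subsequence, it also converges almost everywhere.

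By \eqref{incl} and \eqref{cc}, $\varphi^n\to f(\cdot,y,Y)$ almost everywhere along this subsequence. By \eqref{growth}, the functions $|\varphi^n|^2$ are uniformly integrable, so the convergence holds in $L^2$. By \eqref{est}, $(y,Y)$ agrees almost everywhere with the solution of \eqref{linear} with data $y_T$ and $f(\cdot,y,Y)$. That solution is a transposition solution of \eqref{bsee}.\endpf

Suppose that $H=\R^m$ and $A=0$. Then \eqref{mild} shows that $y-\int_0^\cdot\varphi\,ds$ is a square integrable martingale. The identity \eqref{dual} identifies $Y$ as the integrand of its projection onto the stochastic integrals with respect to $w$. We therefore obtain Peano's theorem for BSDEs.

\begin{corollary}\label{cor}
If $f$ is continuous in $(y,z)$ and satisfies \eqref{lin}, then \eqref{bsde} has a square integrable adapted solution $(y,Y,N)$ for every $m\in\N$ and every $y_T\in L^2_{\cF_T}(\Omega;\R^m)$. If $\F$ is generated by $w$, then $N=0$.
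\end{corollary}

\section{Solvability of quadratic systems}\label{s4}

In this section $H=\R^m$ and $A=0$.

\begin{theorem}\label{th-quad}
Assume that every $\F$-martingale is continuous, and that $f$ is continuous in $(y,z)$ and satisfies {\rm(Q)}. Then, for every bounded $\cF_T$-measurable $y_T$, the system \eqref{bsde} has a solution $(y,Y,N)$ such that $y$ is bounded and continuous, and
\begin{equation}\label{bmo}
\E\Big[\int_t^T|Y|^2ds\,\Big|\,\cF_t\Big]\le C,\qquad t\in[0,T].
\end{equation}
\end{theorem}

\begin{remark}
The filtration may be Brownian. Let $z^j$ be the rows of $z$. Taking the vectors $a_i$ to be $\pm\sqrt m\,e_j$, we see that {\rm(Q)} holds whenever $|f^j|\le g+L|z^j|(1+|z|)$ for all $j$. An example is
$$
f^j(t,z)=\Big\langle z^j,\sum_{l=1}^mz^l\Big\rangle-\frac12|z^j|^2-c_j(t),
$$
with bounded progressive $c_j$. This system arises from the $m$-player game in which the drift is the sum of the controls and each player pays a quadratic cost for his own control.
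\end{remark}

We begin with the approximation scheme. The condition on the $a_i$ implies that $M\ge2$ and that
\begin{equation}\label{qgrowth}
|z|\le\sqrt d\,\sum_{i=1}^M|z^\top a_i|,\qquad |f(t,y,z)|\le g(t)+C(1+|z|^2).
\end{equation}
Let $\theta_k$ be a smooth probability density on $\R^m\times\R^{m\times d}$, supported in the ball of radius $1/k$. Let $\kappa:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$
f_k(t,y,z)=\chi_{\{g(t)\le k\}}\,\kappa(|z|/k)\int f(t,y+y',z+z')\,\theta_k(y',z')\,dy'dz' .
$$
Each $f_k$ is bounded and uniformly Lipschitz, and it vanishes for $|z|\ge2k$. The convergence \eqref{cc} holds. For $|z|\le2k$ and $|z'|\le1/k$,
$$
|(z+z')^\top a_i|(1+|z+z'|)\le2|z^\top a_i|(1+|z|)+4|a_i| .
$$
Hence, after doubling $L$ and adding a constant to $g$, we may assume that all the $f_k$ satisfy \eqref{Q} and \eqref{qgrowth}.

For a process $y$, define $u=(u_1,\dots,u_M)$ by
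$$
u_i(t)=\langle a_i,y(t)\rangle+\int_0^tg\,ds .
$$
Choose a constant $B_0$ with $\langle a_i,y_T\rangle+\int_0^Tg\,ds\le B_0$ for all $i$. Define $\cS^n_t$ as in Section \ref{s3}, using the present $f_k$, with the additional requirement that $u_i\le B_0$ on $[t,T]$ for all $i$. This requirement gives $|y|\le B_0$, and so $|u_i|\le B_1$ for a constant $B_1$.

For an element of $\cS^n_t$, the process $y$ is continuous, and
\begin{equation}\label{ui}
du_i=\alpha_i\,dt+\zeta_i\cdot dw+dN_i,\qquad
\zeta_i=Y^\top a_i,\qquad
\alpha_i\ge-L|\zeta_i|(1+|Y|).
\end{equation}
Here $N_i=\langle a_i,N\rangle$ is a continuous martingale orthogonal to $w$.

\begin{lemma}\label{lm-ext}
For $s<t$ in $D$, every element of $\cS^n_t$ has an extension in $\cS^n_s$.
\end{lemma}

{\it Proof}\,: Solve the equation on $[s,t]$ with generator $f_n$ and terminal value $y(t)$. The solution is bounded, because $f_n$ and $y(t)$ are. Since $f_n$ vanishes for $|z|\ge2n$, on $[s,t]$ we have \eqref{ui} with $\alpha_i\ge-L(1+2n)|\zeta_i|$.

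Put $\beta=L(1+2n)\zeta_i/|\zeta_i|$, with $\beta=0$ where $\zeta_i=0$. Apply Girsanov's theorem with this bounded process. Under the new measure, $w-\int\beta\,dt$ is a Brownian motion and $N_i$ is still a local martingale. Hence the bounded process $u_i$ is a submartingale on $[s,t]$. Since $u_i(t)\le B_0$, we get $u_i\le B_0$ on $[s,t]$.\endpf

The next lemma gives submartingales under the original measure. Each of them follows one chosen coordinate of $u$ as closely as we wish.

\begin{lemma}\label{lm-lyap}
For each $i\in\{1,\dots,M\}$ and $\varepsilon>0$, there are a continuous function $h$ on $[-B_1,B_1]^M$ and a constant $C_h$ such that
\begin{equation}\label{order}
v_i-v'_i\le\varepsilon+\big(h(v)-h(v')\big)^+\qquad\mbox{for all }v,v'\in[-B_1,B_1]^M,
\end{equation}
and such that $h(u(t))+C_ht-\int_0^t|Y|^2ds$ is a submartingale for every $n$ and every $(y,Y,\varphi)\in\cS^n_0$.
\end{lemma}

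{\it Proof}\,: After relabelling, we may take $i=1$. Put $\lambda=\frac12(8L^2M+1)^{-1/2}$. Starting from $h_{M+1}=0$, define successively, for $j=M,\dots,1$,
$$
h_j(v)=\exp\big(\gamma_j(v_j+B_1)+h_{j+1}(v)\big)\ge1 .
$$
The constants are chosen so that
$$
\gamma_j\ge\frac{2\sqrt d\,MK_j}{\lambda},\qquad K_j=\max_{[-B_1,B_1]^M}h_{j+1}\cdots h_M\quad(K_M=1).
$$
This is possible because $K_j$ depends only on $\gamma_{j+1},\dots,\gamma_M$. We also require that $\gamma_1\ge\max\{1,K_1/\varepsilon\}$, and we set $h=h_1$. Since $0\le h_2\le K_1$ and $h\ge1$,
$$
\gamma_1(v_1-v_1')-K_1\le\log h(v)-\log h(v')\le\big(h(v)-h(v')\big)^+ .
$$
This proves \eqref{order}.

Put $X_j=h_j(u)$ and $P_j=X_1\cdots X_j$. Define $\eta_{M+1}=0$ and
$$
\eta_j=\gamma_j\zeta_j+X_{j+1}\eta_{j+1},\qquad\Sigma=\sum_{j=1}^MP_j|\eta_j|^2 .
$$
By It\^o's formula and backward induction on $j$, the martingale part of $\gamma_ju_j+X_{j+1}$ is $\int\eta_j\cdot dw$ plus a continuous local martingale orthogonal to $w$. Hence the finite variation parts $V_j$ of the $X_j$ satisfy
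$$
dV_j\ge X_j\Big(\gamma_j\alpha_j+\frac12|\eta_j|^2\Big)dt+X_j\,dV_{j+1}.
$$
Iterating, we get $dV_1\ge\sum_jP_j(\gamma_j\alpha_j+\frac12|\eta_j|^2)\,dt$. Now
\begin{equation}\label{zeta}
\gamma_j|\zeta_j|\le|\eta_j|+X_{j+1}|\eta_{j+1}|,
\end{equation}
and so $\sum_jP_j\gamma_j|\zeta_j|\le2\sum_jP_j|\eta_j|$. By \eqref{ui}, Young's inequality and $P_j\le P_M$,
\begin{equation}\label{drift}
\begin{aligned}
dV_1&\ge\sum_{j=1}^MP_j\Big(\frac12|\eta_j|^2-2L|\eta_j|(1+|Y|)\Big)dt\\
&\ge\Big(\frac14\Sigma-8L^2MP_M(1+|Y|^2)\Big)dt .
\end{aligned}
\end{equation}

On the other hand, $|\eta_j|\le(\Sigma/P_j)^{1/2}$, and both $P_M/P_j$ and $X_{j+1}$ are at most $K_j$. Thus \eqref{zeta} gives
$$
\gamma_jP_M^{1/2}|\zeta_j|\le(P_M/P_j)^{1/2}\big(1+X_{j+1}^{1/2}\big)\Sigma^{1/2}\le2K_j\Sigma^{1/2}.
$$
By \eqref{qgrowth} and the choice of the $\gamma_j$, we obtain $P_M|Y|^2\le\lambda^2\Sigma$. Insert this in \eqref{drift}, and recall that $P_M$ is bounded and at least $1$. The result is
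$$
dV_1\ge(|Y|^2-C_h)\,dt
$$
for a constant $C_h$. The process in the statement is therefore a local submartingale. It is dominated by an integrable variable, so it is a submartingale.\endpf

{\it Proof of Theorem \ref{th-quad}}\,: There are three steps.

\medskip

{\bf Step 1.} Pasting along a set in $\cF_t$ preserves $\cS^n_t$. By Lemma \ref{lm-ext}, the families $(y(r))_{r\in D_t}$, with $(y,Y,\varphi)\in\cS^n_t$, form a backward scheme with values in the closed ball of radius $B_0$. Theorem \ref{th-comp} gives $(y^n,Y^n,\varphi^n)\in\cS^n_0$ such that $y^n(r)$ converges in $L^2$ for every $r\in D$. Denote the limit by $y(r)$. Let $u^n$ and $u$ correspond to $y^n$ and $y$. We show that the paths of $y$ are almost surely uniformly continuous on $D$.

Fix $i$ and $\varepsilon$, take $h$ from Lemma \ref{lm-lyap}, and put
$$
X^n(t)=h(u^n(t))+C_ht,\qquad X(r)=h(u(r))+C_hr .
$$
The $X^n$ are uniformly bounded submartingales. Write $X^n=\mu^n+V^n$, where $\mu^n$ is a martingale and $V^n$ is continuous and increasing, with $V^n(0)=0$. We shall use the energy inequality for a continuous adapted increasing process $V$ with $V(0)=0$:
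\begin{equation}\label{energy}
\E[V(T)-V(t)\mid\cF_t]\le c\ \mbox{ for all }t\quad\Longrightarrow\quad\E V(T)^2\le2c^2 .
\end{equation}
It shows that $\mu^n(T)$ is bounded in $L^2$. Let $\mu(T)$ be the weak limit of a subsequence, and put $\mu(t)=\E[\mu(T)\mid\cF_t]$. By the assumption on $\F$, the martingale $\mu$ is continuous.

For $r\in D$, the variable $X(r)-\mu(r)$ is the weak limit of $V^n(r)$ along this subsequence. Hence $X-\mu$ is almost surely increasing on $D$. It follows that, almost surely,
$$
\lim_{\delta\to0}\ \sup_{r,r'\in D,\ r\le r'\le r+\delta}\big(h(u(r))-h(u(r'))\big)^+=0 .
$$
By \eqref{order} and the continuity of $\int_0^\cdot g\,ds$, we deduce that
$$
\limsup_{\delta\to0}\ \sup_{r,r'\in D,\ r\le r'\le r+\delta}\langle a_i,y(r)-y(r')\rangle\le\varepsilon .
$$
This holds almost surely for all $i$ and all rational $\varepsilon>0$. Since $|v|\le\max_i\langle a_i,v\rangle$, the asserted uniform continuity follows. We extend $y$ to a bounded continuous adapted process on $[0,T]$.

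\medskip

{\bf Step 2.} We prove that
\begin{equation}\label{unif}
\E\sup_{t\in[0,T]}|y^n(t)-y(t)|^2\to0 .
\end{equation}
With $i$, $\varepsilon$ and $h$ as above, $X$ is now a bounded continuous process on $[0,T]$. For $\delta=2^{-l}T$, put
$$
\Theta_{n,l}=\max_{0\le j\le2^l}|X^n(j\delta)-X(j\delta)|+\sup_{|t-t'|\le\delta}|X(t)-X(t')| .
$$
For $t\in[(j-1)\delta,j\delta]$, the submartingale property gives
$$
X^n(t)-X(t)\le\E[X^n(j\delta)-X(t)\mid\cF_t]\le\E[\Theta_{n,l}\mid\cF_t].
$$
By Doob's inequality,
$$
\E\sup_t\big((X^n(t)-X(t))^+\big)^2\le4\,\E\Theta_{n,l}^2 .
$$
The right side tends to $0$ when we let $n\to\infty$ and then $l\to\infty$. By \eqref{order},
$$
\langle a_i,y^n(t)-y(t)\rangle\le\varepsilon+(X^n(t)-X(t))^+ .
$$
Taking the maximum over $i$, and then letting $n\to\infty$ and $\varepsilon\to0$, we obtain \eqref{unif}.

\medskip

{\bf Step 3.} By Lemma \ref{lm-lyap}, the $Y^n$ satisfy \eqref{bmo} with a common constant. By \eqref{energy} and \eqref{qgrowth}, the variables $\int_0^T|\varphi^n|ds$ are bounded in $L^2(\Omega)$. Let $N^n$ be the orthogonal martingale associated with $y^n$. It\^o's formula for $|y^n-y^k|^2$ gives
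$$
\E\int_0^T|Y^n-Y^k|^2ds+\E|N^n(T)-N^k(T)|^2
\le2\,\E\Big(\sup_t|y^n-y^k|\int_0^T|\varphi^n-\varphi^k|ds\Big).
$$
The right side tends to $0$ by \eqref{unif}. Hence $Y^n\to Y$ and $N^n\to N$ in $L^2$, where $Y$ satisfies \eqref{bmo} and $N$ is a martingale orthogonal to $w$.

Along a subsequence, $(y^n,Y^n)\to(y,Y)$ almost everywhere. Then \eqref{incl} and \eqref{cc} give $\varphi^n\to f(\cdot,y,Y)$ almost everywhere. This convergence also holds in $L^1$, because $|\varphi^n|\le g+C(1+|Y^n|^2)$ and $|Y^n|^2$ converges in $L^1$. Passing to the limit in the equation for $y^n$, we obtain \eqref{bsde}.\endpf

\section{Nash equilibria for games with random coefficients}\label{s5}

The filtration is again arbitrary. Consider $m$ players. Player $i$ chooses a progressive process $u_i$ with values in a separable metric space $U_i$. Write $u=(u_1,\dots,u_m)$ and $U=U_1\times\cdots\times U_m$. We make two assumptions.

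\medskip

\noindent{\bf (G1)} {\it The maps $b:[0,T]\times\Omega\times U\to\R^d$ and $c_i:[0,T]\times\Omega\times U\to\R$ are bounded, and measurable for the product of the progressive and Borel $\sigma$-fields. The terminal costs $\xi_i$ belong to $L^2_{\cF_T}(\Omega;\R)$.}

\medskip

Let $\P^u$ be the measure whose density is the stochastic exponential of $\int b(t,u(t))\cdot dw$ at time $T$. Then $w^u=w-\int_0^\cdot b(t,u(t))dt$ is a $\P^u$-Brownian motion. Player $i$ minimizes
$$
\mathcal J_i(u)=\E^u\Big[\xi_i+\int_0^Tc_i(t,u(t))\,dt\Big].
$$
For example, let $x$ solve $dx=Ax\,dt+\sigma(t,x)\,dw$ under $\P$. Under $\P^u$ it solves the controlled evolution equation
$$
dx=\big[Ax+\sigma(t,x)b(t,u(t))\big]dt+\sigma(t,x)\,dw^u,
$$
and $b$, $c_i$ and $\xi_i$ may depend on the whole past of $x$.

For $z\in\R^{m\times d}$ with rows $z^i$, define the Hamiltonians
$$
\mathbb H_i(t,z,u)=\langle z^i,b(t,u)\rangle+c_i(t,u).
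$$
We write $(v,u_{-i})$ for $u$ with its $i$-th entry replaced by $v$. Our second assumption is the generalized Isaacs condition used in \cite{HLP}.

\medskip

\noindent{\bf (G2)} {\it There is a $U$-valued map $\hat u(t,\omega,z)$, measurable in the same sense, such that for every $i$ the function $z\mapsto\mathbb H_i(t,z,\hat u(t,z))$ is continuous and}
$$
\mathbb H_i(t,z,\hat u(t,z))\le\mathbb H_i\big(t,z,(v,\hat u_{-i}(t,z))\big),\qquad\forall\,v\in U_i .
$$

For instance, (G2) holds if each $U_i$ is a compact convex subset of a Euclidean space, $b$ is affine in $u$, and $c_i$ is the sum of a continuous strictly convex function of $u_i$ and a continuous function of $u_{-i}$. The following result was obtained in \cite{HLP} for Markovian data.

\begin{theorem}\label{th-game}
Under {\rm(G1)} and {\rm(G2)}, the game has a Nash equilibrium. That is, there is a control $\bar u$ such that
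$$
\mathcal J_i(\bar u)\le\mathcal J_i(u_i,\bar u_{-i})
$$
for every $i$ and every control $u_i$ of player $i$.
\end{theorem}

{\it Proof}\,: The generator $f^i(t,z)=-\mathbb H_i(t,z,\hat u(t,z))$ is continuous in $z$ and has linear growth. By Corollary \ref{cor}, the system \eqref{bsde} with $y_T=(\xi_1,\dots,\xi_m)$ has a solution $(y,Y,N)$. Put $\bar u(t)=\hat u(t,Y(t))$. For any control $u$,
$$
dy^i=\big[\mathbb H_i(t,Y,u)-\mathbb H_i(t,Y,\bar u)-c_i(t,u)\big]dt+Y^i\cdot dw^u+dN^i .
$$
Since $N^i$ is orthogonal to $w$, the last two terms are $\P^u$-local martingales. They are $\P^u$-martingales, because the density of $\P^u$, $(\int_0^T|Y|^2dt)^{1/2}$ and $\sup_t|N(t)|$ all belong to $L^2(\P)$. Moreover, $\P^u=\P$ on $\cF_0$. Therefore
$$
\mathcal J_i(u)=\E\,y^i(0)+\E^u\int_0^T\big[\mathbb H_i(t,Y,u)-\mathbb H_i(t,Y,\bar u)\big]dt .
$$
The integrand vanishes for $u=\bar u$. By (G2), it is nonnegative for $u=(u_i,\bar u_{-i})$. This proves the theorem.\endpf

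\end{document}
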